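# Anderson localization on the line and on strips without moments or stationarity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Anderson model on $\mathbb Z$, or on a strip of any width, is localized for every single-site law that is not a point mass. No moment or regularity assumption is needed. The result is exponential dynamical localization in expectation, with no energy cutoff. It also holds for non-identically distributed potentials in an arbitrary bounded background, including a magnetic field. In addition, we remove the moment assumption for localization of general stationary quasi-one-dimensional operators with random hopping.

## 1. Introduction

Fix $W\ge1$. On $\ell^2(\mathbb Z;\mathbb C^W)$ consider
$$(H\psi)(n)=L_{n+1}\psi(n+1)+L_n^*\psi(n-1)+B_n\psi(n),\tag{1}$$
where $L_n$ is invertible and $B_n$ is Hermitian. We call $(L_n,B_n)$ the *data of slice* $n$. The data of different slices are always independent. The Anderson model on a strip is the case where $L_n=1$ and $B_n$ is the adjacency matrix of a path plus an i.i.d. diagonal.

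In all our models $\liminf\|L_n\|<\infty$ almost surely at both ends of $\mathbb Z$. Summation by parts then excludes nonzero $\ell^2$ solutions of $H\psi=\pm i\psi$, so $H$ is essentially self-adjoint on finitely supported sequences.

Let $\Pi_x$ be the projection onto slice $x$. For an open interval $I$ put
$$Q_I(x,y)=\sup\{\|\Pi_xF(H)\Pi_y\|:\ F\text{ Borel},\ |F|\le \mathbf 1_I\}.$$
We say that $H$ is *spectrally localized* if it has pure point spectrum and all its eigenfunctions decay exponentially.

### Previous results

For laws with no regularity, such as laws with atoms, the best results I know are the following.

* Carmona, Klein and Martinelli [CKM] proved spectral localization for $W=1$ and non-constant i.i.d. potentials with $\mathbb E|V|^\alpha<\infty$ for some $\alpha>0$. Klein, Lacroix and Speis [KLS] extended this to strips. Ge and Zhao [GZ] proved exponential dynamical localization in expectation for the classical model with $W=1$.
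* Macera and Sodin [MS] treated real i.i.d. operators (1) under algebraic conditions and the assumption $\mathbb E(\|B_0\|^\alpha+\|L_0\|^\alpha+\|L_0^{-1}\|^\alpha)<\infty$. They obtained sharp almost sure decay of $Q_I$ for bounded $I$, and raised the question of weakening the moment assumption.
* Hurtado [H] gave a partial answer. He proved spectral localization for the Anderson model with $W=1$ when $\mathbb E(\log^+|V|)^p<\infty$ for some $p>11$.
* Gorodetski and Kleptsyn [GK] proved spectral and dynamical localization for $W=1$ and independent, non-identically distributed potentials that are uniformly bounded and have variance bounded below. I also recall a 2025 preprint of K. Zieber extending this, still for $W=1$, to unbounded potentials under a uniform moment bound.

For general laws, these results leave two questions open. Is any moment needed? Is the non-stationary model localized on strips? We answer both.

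### New results

**Theorem A.** Let $R,\delta,p>0$. Let $B_n=A_n+\operatorname{diag}(V_{n,1},\dots,V_{n,W})$, where $L_n$ and $A_n=A_n^*$ are deterministic and $\|L_n\|,\|L_n^{-1}\|,\|A_n\|\le R$. Suppose that the real random variables $V_{n,i}$ are independent, and that two independent copies $V',V''$ of any one of them satisfy
$$\mathbb P\big(|V'|\le R,\ |V''|\le R,\ |V'-V''|\ge\delta\big)\ge p.\tag{2}$$
Then there are $C,\lambda>0$, depending only on $W,R,\delta,p$, such that
$$\mathbb E\,Q_{\mathbb R}(x,y)\le Ce^{-\lambda|x-y|}\qquad(x,y\in\mathbb Z).$$
Almost surely $H$ is spectrally localized.

Every law that is not a point mass satisfies (2) for some $R,\delta,p$. This gives:

**Corollary.** The Anderson model on $\mathbb Z$ or on a strip is spectrally and exponentially dynamically localized for **every** non-constant i.i.d. potential.

Condition (2) also holds for uniformly bounded potentials with variance bounded below. So Theorem A extends non-stationary localization to all widths, and covers Bernoulli disorder added to any bounded potential on a strip. Grouping consecutive sites into slices, it also covers every nontrivial finite-range, translation-invariant, self-adjoint hopping on $\mathbb Z$.

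For the second theorem define the transfer matrix
$$T(L,M)=\begin{pmatrix}ML^{-1}&-L^*\\ L^{-1}&0\end{pmatrix}.$$

**Theorem B.** Let the pairs $(L_n,B_n)$ be real and i.i.d. Suppose that for each real $E$ the matrices $T(L,E-B)$, with $(L,B)$ in the support, generate a Zariski dense subgroup of $\mathrm{Sp}(2W,\mathbb R)$. Then for each bounded $I$ there are $C,\lambda>0$ with $\mathbb E\,Q_I(x,y)\le Ce^{-\lambda|x-y|}$. Almost surely $H$ is spectrally localized.

This covers the model of [MS] with its moment assumption deleted. Their remaining assumptions are:

1. $L_0$ and $B_0$ are independent.
2. The Zariski closure of the group generated by $\{LL'^{-1}:L,L'\in\operatorname{supp}L_0\}$ meets $\operatorname{supp}L_0$.
3. The set $\operatorname{supp}B_0$ has no nontrivial common invariant subspace, and it contains two matrices whose difference has rank one.

Zariski density follows as in [MS]. Since $T(L,M)=T(1,M)\operatorname{diag}(L^{-1},L^*)$, conditions 1 and 2 put every $T(1,E-B)$ in the Zariski closure. Goldsheid's theorem [Go] states that under condition 3 these matrices generate a Zariski dense subgroup for every real $E$.

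Our constants come from compactness arguments. We do not identify the optimal decay rate. In this generality Lyapunov exponents may be infinite or fail to exist.

### Method

The usual Wegner estimate fails here. For $W=1$, if $V_0$ equals an atom $a$ and $|V_{\pm1}|\ge t$, there is an eigenvalue within $O(1/t)$ of $a$ in every finite interval containing these sites. The probability of this event can decay arbitrarily slowly in $t$.

We use instead an argument resembling the one behind the synchronization theorem of Gelfert and Salcedo [GS, Theorem 1.4]. There, from any state, one reaches a contracting region with probability bounded below, and after each failure one starts again. This gives estimates that are uniform in the initial state and use no bound on the derivatives of the maps. For transfer matrices acting on Lagrangian subspaces, our argument likewise needs no moments.

In Section 4 we use a counting form of Gouëzel's pivoting argument [Gou], which Péneau [P] adapted to matrices. The outcome is a weak bound: with exponentially high probability, the Green function is bounded *somewhere* in a given window, whatever lies outside the window. Section 3 shows that this bound alone implies localization. Sections 5–7 construct the contracting blocks. They adapt the minimal-rank argument of Guivarc'h–Raugi and Goldsheid–Margulis [GR, GM], with Ramsey's theorem in place of stationarity.

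## 2. Transfer matrices

Inner products are antilinear in the first variable. Put
$$\Psi_n=\Gamma_n\psi=(L_{n+1}\psi(n+1),\psi(n))\in\mathbb C^{2W},\qquad T_n=T(L_n,E-B_n).$$
For every sequence $\psi$,
$$\Psi_n-T_n\Psi_{n-1}=\big(((H-E)\psi)(n),\,0\big).\tag{3}$$
With $U(D)=\begin{pmatrix}1&D\\0&1\end{pmatrix}$, we have
$$T(L,M+D)=U(D)T(L,M),\qquad T(L,M+D)^*=U(-L^{*-1}DL^{-1})T(L,M)^*.\tag{4}$$

Let $\Omega=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$ and $\omega(w,w')=\langle w,\Omega w'\rangle$. Let $\mathcal G$ be the group of complex matrices preserving $\omega$. It is closed under adjoints, and it contains $T(L,M)$ for Hermitian $M$. A *Lagrangian* is a $W$-dimensional subspace $F$ on which $\omega$ vanishes. Then $F^\perp=\Omega F$ is also Lagrangian.

The group $\mathcal G$ acts on $\mathbb V=\bigwedge^W\mathbb C^{2W}$. **For $g\in\mathcal G$, the norm $\|g\|$ and the singular values $\operatorname{sv}_j(g)$ refer to this action.** We write $\hat g=g/\|g\|\in\operatorname{End}\mathbb V$.

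Let $\mathcal L\subset\mathbb V$ be the compact set of unit decomposable vectors representing Lagrangians. Let $\xi_0\in\mathcal L$ represent $\mathbb C^W\oplus0$. We use two facts.

**(F1)** Let $\xi,\varphi\in\mathcal L$ represent $F,F'$. Then $\langle\varphi,\xi\rangle\ne0$ if and only if $F\cap F'^\perp=0$. Moreover $\operatorname{dist}(w,F'^\perp)\ge|\langle\varphi,\xi\rangle|\,|w|$ for $w\in F$.

Indeed, $|\langle\varphi,\xi\rangle|$ is the product of the singular values of the orthogonal projection $F\to F'$, and these are at most $1$.

**(F2)** For $g\in\mathcal G$ there are $f,v\in\mathcal L$ with $\hat gf=v$ and $\hat g^*v=f$. Hence $\|\hat g-vf^*\|=\operatorname{sv}_2(\hat g)$.

To see this, note that on $\mathbb C^{2W}$ the matrix $\Omega$ exchanges the $t$- and $t^{-1}$-eigenspaces of $g^*g$. On the $1$-eigenspace $\Omega$ has trace zero, so that space has an isotropic subspace of half its dimension. Adding the eigenspaces with $t>1$ gives a Lagrangian spanned by $W$ top singular vectors. Let $f$ represent it.

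## 3. A criterion for localization

For a finite interval $\Lambda$, let $H_\Lambda$ be the restriction of $H$ to $\Lambda$. A *cut* of an interval is an integer $n$ such that $n$ and $n+1$ both belong to it. For a cut of $\Lambda$ put
$$G_n(z)=\operatorname{tr}\Gamma_n(H_\Lambda-z)^{-1}\Gamma_n^*,$$
with $G_n=\infty$ on the spectrum of $H_\Lambda$. Consider the following condition at a real energy $E$, with constants $K,\mu>0$.

**(W)** For all finite intervals $J\subset\Lambda$, and *all fixed values of the data outside $J$*,
$$\mathbb P\big(|G_n(E)|>K\text{ for every cut }n\text{ of }J\big)\le Ke^{-\mu|J|}.$$

**Theorem 1.** Suppose (W) holds for all $|E|\le4E_1$, and let $I=(-E_1,E_1)$. Then $\mathbb E\,Q_I(x,y)\le Ce^{-\lambda|x-y|}$, where $C,\lambda>0$ depend only on $W,K,\mu$. Almost surely $H$ is spectrally localized in $I$.

As in [JZ, MS], we test one region at finitely many energies determined by an independent region. Here those energies are complex.

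*Proof.* An *eigenpair* $(E,\psi)$ means a normalized eigenfunction of $H_\Lambda$ with $E\in I$. For $z$ in the open upper half-plane $\mathbb C_+$, write $p_z(E)=\operatorname{Im}z/|E-z|^2$.

**Step 1.** *Let $z\in\mathbb C_+$, let $J\subset\Lambda$ have $k$ slices, and fix the data outside $J$. With probability at least $1-4Ke^{-\mu k}$, some cut $n$ of $J$ satisfies*
$$p_z(E)|\Psi_n|^2\le16Kk\quad\text{for all eigenpairs}.\tag{5}$$

If $|z|>2E_1$, then $p_z\le1/E_1\le2p_{iE_1}$ on $I$. It therefore suffices to treat $|z|\le2E_1$, with the bound $8Kk$. By the spectral theorem, $p_z(E)|\Psi_n|^2\le\operatorname{Im}G_n(z)$.

Let $t$ be an independent real variable with density $p_z/\pi$. Then $\mathbb P_t(|t|\le4E_1)\ge1/2$. The function $-1/(G_n+iK)$ is bounded and analytic in $\mathbb C_+$, so the Poisson formula gives
$$\frac{\mathbb P_t(|G_n(t)|\le K)}{2K}\le\mathbb E_t\frac{K}{G_n(t)^2+K^2}=\operatorname{Im}\frac{-1}{G_n(z)+iK}\le\frac1{\operatorname{Im}G_n(z)}.$$
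Suppose $\operatorname{Im}G_n(z)>8Kk$ at every cut of $J$. Then, with $t$-probability at least $1/4$, we have $|t|\le4E_1$ and $|G_n(t)|>K$ at every cut of $J$. Fubini's theorem and (W) prove the claim.

**Step 2.** For an interval $\Delta=[m+1,n]\subsetneq\Lambda$, let $\alpha(\Delta)$ be the sum of $|\Psi_j|^2$ over those $j\in\{m,n\}$ that are cuts of $\Lambda$. *There are $W|\Delta|$ points $\zeta\in\mathbb C_+$, depending only on the data in $\Delta$, such that every eigenpair satisfies*
$$\|\psi_\Delta\|^2\le2\alpha(\Delta)\sum_\zeta p_\zeta(E).\tag{6}$$

Here $\psi_\Delta$ is the restriction of $\psi$ to $\Delta$. Put $Su=(L_{m+1}u(m+1),u(n))$. Here and below, omit a component if the corresponding endpoint is not a cut of $\Lambda$.

Let $\zeta$ run over the eigenvalues of $\mathsf A=H_\Delta+iS^*S$, with algebraic multiplicity. A unit eigenvector $u$ satisfies $\operatorname{Im}\zeta=|Su|^2$. If $Su=0$, then $u$ is an eigenvector of $H_\Delta$ vanishing on an end slice, and (3) forces $u=0$. Thus $\zeta\in\mathbb C_+$.

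The eigenvalue equation reads
$$(\mathsf A-E)\psi_\Delta=S^*\chi,\qquad \chi=iS\psi_\Delta-(\psi(m),L_{n+1}\psi(n+1)),$$
and $|\chi|^2\le2\alpha(\Delta)$. For $\mathsf R=(\mathsf A-E)^{-1}$ we have $\mathsf R-\mathsf R^*=-2i\,\mathsf RS^*S\mathsf R^*$. Hence
$$\|\mathsf RS^*\|_{HS}^2=-\operatorname{Im}\operatorname{tr}\mathsf R=\sum_\zeta p_\zeta(E),$$
which proves (6).

**Step 3.** *For $\zeta\in\mathbb C_+$ and an integer $N\ge1$, there is a set $Z(\zeta)\subset\mathbb C_+$ of at most $4N^2$ points with*
$$\max_{z\in Z(\zeta)}p_z(E)\ge\frac N2\,p_\zeta(E)\qquad(E\in\mathbb R).\tag{7}$$

By translation and scaling, assume $\zeta=i$. Take
$$Z(i)=\{iN\}\cup\{(j+i)/N:j\in\mathbb Z,\ |j|\le N^2\}.$$
If $|E|\ge N$, then $p_{iN}(E)\ge N/(2E^2)\ge Np_i(E)/2$. If $|E|\le N$, choose $j$ with $|E-j/N|\le1/N$. Then $p_{(j+i)/N}(E)\ge N/2$, while $p_i\le1$.

**Step 4.** *There are $C,\lambda_1>0$ such that, for $x,y\in\Lambda$, with probability at least $1-Ce^{-\lambda_1|x-y|}$ every eigenpair satisfies*
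$$|\psi(x)|\,|\psi(y)|\le Ce^{-\lambda_1|x-y|}.\tag{8}$$

We may assume $k=\lfloor(|x-y|-1)/2\rfloor\ge1$. Let $\mathcal D_x$ be the family of intervals $\Delta$ with $x\in\Delta\subset\Lambda\cap[x-k,x+k]$. Let $Z_x$ be the union of the sets $Z(\zeta)$ over all points $\zeta$ that Step 2 assigns to these intervals. Then $|Z_x|\le Ck^3N^2$, and $Z_x$ depends only on the data in $[x-k,x+k]$.

For an eigenpair put
$$\alpha_x=\min_{\Delta\in\mathcal D_x}\alpha(\Delta),\qquad\beta_x=\max_{z\in Z_x}p_z(E).$$
Define the same objects for $y$. By (6) and (7),
$$|\psi(x)|^2\le\frac{12Wk}{N}\alpha_x\beta_x,\qquad|\psi(y)|^2\le\frac{12Wk}{N}\alpha_y\beta_y.\tag{9}$$

The windows $[y-k,y-1]$ and $[y+1,y+k]$ are disjoint from $[x-k,x+k]$. So Step 1 applies to each $z\in Z_x$ and each of these windows that is contained in $\Lambda$. The resulting cuts bound an interval in $\mathcal D_y$. If a window is not contained in $\Lambda$, extend this interval to the end of $\Lambda$ on that side instead.

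Do the same with $x$ and $y$ exchanged. Outside an event of probability at most $Ck^3N^2e^{-\mu k}$, every eigenpair satisfies
$$\alpha_y\beta_x\le32Kk,\qquad\alpha_x\beta_y\le32Kk.$$
Multiplying the two inequalities in (9) now gives $|\psi(x)||\psi(y)|\le384WKk^2/N$. Take $N=\lceil e^{\mu k/4}\rceil$.

**Step 5: summation.** Let $d=|x-y|\ge1$. With probability at least $1-Ce^{-\lambda_1d}$, the bound (8) holds for all pairs $(x,u)$ with $u\in\Lambda$ and $|u-x|\ge d$. On this event,
$$|\psi(x)|^2\sum_{|u-x|\ge r}|\psi(u)|^2\le Ce^{-2\lambda_1r}\qquad(r\ge d).\tag{10}$$

Fix an orthonormal eigenbasis of the range of $\mathbf 1_I(H_\Lambda)$. Let $r(\psi)$ be the least integer $r\ge d$ with $\sum_{|u-x|<r}|\psi(u)|^2\ge1/2$. By Bessel's inequality, at most $4Wr$ basis vectors have $r(\psi)=r$.

Each of them satisfies $|\psi(x)||\psi(y)|\le Ce^{-\lambda_1r}$. For $r=d$ this is (8). For $r>d$ it follows from (10) at $r-1$. Therefore, on the event above,
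$$\sum_\psi|\psi(x)||\psi(y)|\le C\sum_{r\ge d}re^{-\lambda_1r}.$$
The left side is always at most $W$. So its expectation is at most $Ce^{-\lambda d}$ with $\lambda=\lambda_1/2$, uniformly in $\Lambda$. It dominates $\|\Pi_xF(H_\Lambda)\Pi_y\|$ whenever $|F|\le\mathbf 1_I$.

As $\Lambda\uparrow\mathbb Z$, the operators $H_\Lambda\oplus0$ converge to $H$ in the strong resolvent sense. By Lusin's theorem, the supremum defining $Q_I$ can be restricted to continuous, compactly supported $F$. Fatou's lemma gives the bound on $\mathbb E\,Q_I$.

It follows that almost surely $\sum_ye^{\lambda|x-y|/2}Q_I(y,x)<\infty$ for every $x$. For $u$ supported on one slice, the orbit $\{e^{-itH}\mathbf 1_I(H)u\}$ is therefore precompact. By the RAGE theorem, the spectrum in $I$ is pure point. An eigenspace has dimension at most $2W$ by (3), and for $E\in I$ it is spanned by the exponentially decaying vectors $\mathbf 1_{\{E\}}(H)u$. ∎

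## 4. Links imply (W)

Fix a finite $\frac12$-net $\mathcal N\subset\mathcal L$ and put $\varepsilon_0=1/(64(|\mathcal N|+1))$.

**Definition.** Let $0<\kappa\le1$. A random triple $(a,c,b)\in\mathcal G^3$ is a *$\kappa$-link* if there are deterministic $f,v\in\mathcal L$ such that:

* **(L1)** $\|\hat c-vf^*\|\le\kappa^4/32$ almost surely.
* **(L2)** For every $\xi\in\mathcal L$,
$$\mathbb P(|\langle f,a\xi\rangle|<\kappa|a\xi|)\le\varepsilon_0,\qquad\mathbb P(|\langle v,b^*\xi\rangle|<\kappa|b^*\xi|)\le\varepsilon_0.$$

Thus $c$ contracts strongly, and $a$ is likely to move any given Lagrangian into the region that $c$ contracts. The matrix $b$ does the same for the adjoint.

A block of consecutive slices is *$(\kappa,\rho)$-good at $E$* if the law of its data dominates $\rho\nu$ for a probability measure $\nu$ with the following property. Under $\nu$, the products of the $T_n$ over three fixed consecutive nonempty intervals partitioning the block form a $\kappa$-link $(a,c,b)$.

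**Proposition 2.** Suppose $\Lambda=[n_-,n_+]$ contains $q$ disjoint blocks that are $(\kappa,\rho)$-good at $E$. Fix the remaining data arbitrarily. With probability at least $1-(1-\rho/2)^q$, some cut $n$ of one of the blocks satisfies $|G_n(E)|\le2W(1+8/\kappa^2)$.

*Proof.* Sample each block by first tossing a coin, using $\nu$ with probability $\rho$ and the residual law otherwise. Condition on the coins and on the blocks sampled from residual laws. If $k$ coins succeeded, then
$$T_{n_+}\cdots T_{n_-}=w_k(b_kc_ka_k)w_{k-1}\cdots w_1(b_1c_1a_1)w_0,$$
with independent links and fixed $w_j\in\mathcal G$. We show that the conditional probability of failure is at most $2^{-k}$. This suffices, since $\mathbb E\,2^{-k}=(1-\rho/2)^q$.

*Alignment.* Let $X_{ij}$ be the product of the factors strictly between $c_i$ and $c_j$. The indices $0$ and $k+1$ stand for the two ends of the whole product. Put $\gamma=\kappa^2/2$. For $1\le i<j\le k$, call $(i,j)$ *aligned* if
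$$|\langle f_j,X_{ij}v_i\rangle|\ge\gamma\|X_{ij}\|.$$
For $1\le j\le k$, call $(0,j)$ and $(j,k+1)$ aligned if, respectively,
$$|\langle f_j,X_{0j}\xi_0\rangle|\ge\gamma|X_{0j}\xi_0|,\qquad|\langle v_j,X_{j,k+1}^*\xi_0\rangle|\ge\gamma|X_{j,k+1}^*\xi_0|.$$
Alignment of $(i,j)$ depends only on the links with indices in $[i,j]$.

We claim that, given all links other than $i$ and $j$, alignment fails with probability at most $1/64$. For the end pairs this follows from (L2). For an interior pair write $X=X_{ij}$.

Apply (L2) to $b_i$, with link $j$ fixed. Except with probability $|\mathcal N|\varepsilon_0$, we have $|\langle v_i,X^*\varphi\rangle|\ge\kappa|X^*\varphi|$ for all $\varphi\in\mathcal N$. By (F2), some $\varphi\in\mathcal N$ has $|X^*\varphi|\ge\|X\|/2$. Hence $|Xv_i|\ge\kappa\|X\|/2$.

Next apply (L2) to $a_j$, with link $i$ fixed. Except with probability $\varepsilon_0$, we have $|\langle f_j,Xv_i\rangle|\ge\kappa|Xv_i|$. A union bound proves the claim.

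*Restarting after failures.* Begin with the list $0,1,\dots,k+1$. While the list has a non-aligned pair of neighbours other than $(0,k+1)$, take the leftmost such pair and delete those of its members that lie in $\{1,\dots,k\}$.

Suppose all of $1,\dots,k$ are deleted, and let $\mathcal P$ be the set of pairs used. Then $|\mathcal P|\ge k/2$. Give each index one of four labels: left member of an interior pair, right member of an interior pair, paired with $0$, or paired with $k+1$. Interior pairs are nested or disjoint, like parentheses, so the labels determine $\mathcal P$. There are thus at most $4^k$ possible sets $\mathcal P$.

For each possible $\mathcal P$, fix one order of deletion that produces it. The failure events of the first $t-1$ pairs depend only on links deleted in the first $t-1$ steps. These do not include the members of the $t$-th pair. By the claim, all pairs in $\mathcal P$ fail with probability at most $64^{-k/2}$. So some link survives, except with probability at most $4^k8^{-k}=2^{-k}$.

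*Transversality.* Suppose some link survives. All neighbours in the final list are aligned. We show by induction that each survivor $j$ satisfies
$$|\langle f_j,X_{0j}\xi_0\rangle|\ge\tfrac\gamma4|X_{0j}\xi_0|.\tag{11}$$
For the first survivor this follows from alignment. Assume (11) for $j$. Since $\kappa^4/32=\gamma^2/8$, (L1) shows that $c_jX_{0j}\xi_0$ is a nonzero multiple of $v_j+e$ with $|e|\le\gamma/2$. For the next survivor $j'$,
$$|\langle f_{j'},X_{jj'}(v_j+e)\rangle|\ge\tfrac\gamma2\|X_{jj'}\|\ge\tfrac\gamma4|X_{jj'}(v_j+e)|,$$
which is (11) for $j'$.

Let $j$ be the last survivor and let $n$ be the last slice of $c_j$. Put $\xi=c_jX_{0j}\xi_0$ and $\varphi=X_{j,k+1}^*\xi_0$. The same computation gives $|\langle\varphi,\xi\rangle|\ge\frac\gamma4|\varphi||\xi|$. Consider the Lagrangians
$$F^-=T_n\cdots T_{n_-}(\mathbb C^W\oplus0),\qquad F^+=(T_{n_+}\cdots T_{n+1})^{-1}(0\oplus\mathbb C^W).$$
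The vector $\xi$ represents $F^-$, and $\varphi$ represents $(F^+)^\perp$. By (F1), $\operatorname{dist}(w,F^+)\ge\frac{\kappa^2}8|w|$ for $w\in F^-$.

*The Green function.* Suppose $(H_\Lambda-E)\psi=\Gamma_n^*(u,u')$. The right side equals $u'$ on slice $n$, equals $L_{n+1}^*u$ on slice $n+1$, and vanishes elsewhere. By (3),
$$\Psi_n-(u',0)\in F^-,\qquad\Psi_n-(0,u)\in F^+.$$
Therefore $|\Psi_n|\le(1+8/\kappa^2)|(u,u')|$. Taking $u=u'=0$ shows that $H_\Lambda-E$ is invertible. The general case then bounds $\|\Gamma_n(H_\Lambda-E)^{-1}\Gamma_n^*\|$ by $1+8/\kappa^2$. ∎

No property of the matrices $w_j$ was used except membership in $\mathcal G$. This is why tails play no role.

## 5. Algebraic lemmas

Polynomials and the Zariski topology refer to the real and imaginary parts of matrix entries.

**Lemma 3.** Let $S_1,S_2,\ldots\subset\mathcal G$ each contain the identity, and put $\Sigma_m=\bigcup_{n>m}S_n\cdots S_{m+1}$. For all large $m$, the Zariski closure of $\Sigma_m$ is one and the same subgroup $X$ of $\mathcal G$.

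*Proof.* The closures decrease, so they equal some $X$ for all $m\ge m_0$. If $s\in\Sigma_{m_0}$, then $\Sigma_ns\subset\Sigma_{m_0}$ for large $n$. Hence $Xs\subset X$. Taking the closure in $s$ gives $XX\subset X$. For $x\in X$, the decreasing closed sets $x^jX$ stabilize, so $xX=X$ and $x^{-1}\in X$. ∎

If $\omega(e,e)=0$, the *transvections*
$$\tau_e(t)w=w+t\,\omega(e,w)e\qquad(t\in\mathbb R)$$
form a one-parameter subgroup of $\mathcal G$. For $g\in\mathcal G$ we have $g\tau_e(t)g^{-1}=\tau_{ge}(t)$. Let $e_1,\dots,e_W$ be the standard basis of $\mathbb C^W\oplus0$. Then $U(\operatorname{diag}(t_i))=\prod_i\tau_{e_i}(t_i)$.

Call $\Sigma\subset\mathcal G$ *rich* if it is a Zariski dense subset of a group
$$Y=\langle\tau_e(t):e\in\mathcal E,\ t\in\mathbb R\rangle,$$
where $\mathcal E$ is a set of isotropic vectors that spans $\mathbb C^{2W}$ and contains $ge_1,\dots,ge_W$ for some $g\in\mathcal G$.

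Call a list $s_1,\dots,s_N\in\mathcal G$ *$(\varepsilon,\kappa)$-spreading* if, for all $\varphi,\xi\in\mathcal L$, at most $\varepsilon N$ indices $j$ satisfy $|\langle\varphi,\hat s_j\xi\rangle|<\kappa$. Small perturbations of the list preserve this property, with $\kappa/2$ in place of $\kappa$. Multiplying the list on either side by a fixed $g\in\mathcal G$ preserves it with $\kappa/(\|g\|\|g^{-1}\|)$.

**Lemma 4.** Let $\Sigma\subset Y$ be rich.

(a) For $\varphi,\xi\in\mathcal L$ there is $y\in Y$ with $\langle\varphi,y\xi\rangle\ne0$.

(b) For each $\varepsilon\in(0,1)$, the set $\Sigma$ contains an $(\varepsilon,\kappa)$-spreading list for some $\kappa>0$.

(c) Let $\mathcal K$ be a compact subset of the closure of $\{\hat g:g\in\mathcal G\}$, and let $\pi$ have minimal rank in $\mathcal K$. Suppose every nonzero product $\pi s_q\pi\cdots\pi s_1\pi$ with $s_j\in\Sigma$ is a positive multiple of an element of $\mathcal K$. Then $\pi$ has rank one.

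*Proof.* (a) Let $F,F'$ be Lagrangians and let $0\ne w\in F\cap F'$. Choose $e\in\mathcal E$ with $\omega(w,e)\ne0$. If $u\in F$ and $\tau_e(1)u\in F'$, then
$$0=\omega(w,\tau_e(1)u)=\omega(e,u)\,\omega(w,e).$$
So $\omega(e,u)=0$ and $\tau_e(1)u=u$. Thus $\tau_e(1)F\cap F'$ is contained in $F\cap F'$ and does not contain $w$. Repeating this makes the two Lagrangians transversal. Now use (F1).

(b) Any finite subset of $Y$ lies in the image of a polynomial map $\mathbb R^m\to Y$: concatenate words for its elements and let the parameters of all the transvections vary. Hence a finite product of polynomials, none identically zero on $Y$, is not identically zero on $Y$. By density it is not identically zero on $\Sigma$.

Let $\mathcal A$ be the linear span of $Y$ in $\operatorname{End}\mathbb V$, and let $d=\dim\mathcal A$. By the preceding paragraph, finitely many proper subspaces of $\mathcal A$ cannot cover $\Sigma$. So we can inductively choose $s_1,\dots,s_N\in\Sigma$, with $N\ge d/\varepsilon$, such that any $d$ of them form a basis of $\mathcal A$.

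By (a), fewer than $d$ of the numbers $|\langle\varphi,\hat s_j\xi\rangle|$ vanish. The $d$-th smallest of them is thus a positive continuous function on $\mathcal L\times\mathcal L$. Let $\kappa$ be its minimum.

(c) Let $r=\operatorname{rank}\pi$ and $\mathbb U=\operatorname{ran}\pi$. For $y\in\operatorname{End}\mathbb V$ put $\tilde y=\pi y|_{\mathbb U}\in\operatorname{End}\mathbb U$. The function $\operatorname{sv}_r$ has a positive minimum $\eta$ on $\mathcal K$. If $P=\tilde s_q\cdots\tilde s_1\ne0$, the hypothesis applies to $P\pi$ and gives
$$\operatorname{sv}_r(P)\ge\operatorname{sv}_r(P\pi)\ge\eta\|P\pi\|\ge\eta\operatorname{sv}_r(\pi)\|P\|.$$
So all nonzero products $P$ are invertible, with uniformly bounded condition numbers.

Rescale the nonzero $\tilde s$ to have determinant of modulus one. They generate a relatively compact subsemigroup of $\mathrm{GL}(\mathbb U)$. Its closure is a compact group and therefore preserves an inner product. (If all $\tilde s$ vanish, take any inner product.) For the corresponding adjoint $\dagger$, the operator $\tilde s^\dagger\tilde s$ is scalar for every $s\in\Sigma$.

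This is a polynomial condition, so it holds on $Y$. By homogeneity and continuity, it holds on the norm closure of $\mathbb R_+Y$ in $\operatorname{End}\mathbb V$.

The group $Y$ contains $gU(t1)g^{-1}$. As $t\to\infty$, its action on $\mathbb V$, divided by $t^W$, tends to a positive multiple of $vf^*$ for some $v,f\in\mathcal L$. So the condition holds for $yvf^*y'$, for all $y,y'\in Y$.

By (F2) and compactness, there are $\xi,\varphi\in\mathcal L$ with $\pi\xi=\varphi$ and $\pi^*\varphi=\xi$. Use (a) to choose $y,y'$ with $\langle\xi,yv\rangle\ne0$ and $\langle f,y'\varphi\rangle\ne0$. Then $P=\pi yvf^*y'|_{\mathbb U}$ has rank exactly one, and $P^\dagger P$ is scalar. Hence $r=1$. ∎

## 6. Proof of Theorem A

### 6.1. Bounded two-valued slices

Fix $R'>0$. Let $\Theta$ be the compact set of triples $\theta=(L,M,d)$ with
$$\|L^{\pm1}\|\le R,\qquad M=M^*,\quad\|M\|\le R',\qquad d\in\mathbb R^W,\quad\delta\le|d_i|\le2R.$$
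For a *configuration* $\sigma\in\{0,1\}^W$ put $T[\theta,\sigma]=T(L,M+\operatorname{diag}(\sigma_id_i))$. Given a sequence $(\theta_j)$, an *admissible product over* $(m,n]$ is a product
$$T[\theta_n,\sigma_n]\cdots T[\theta_{m+1},\sigma_{m+1}]$$
with any choice of configurations.

**Lemma 5.** Fix sequences $(\theta_j)$ and $(\sigma_j)$, and let $g_n$ be the corresponding product over $(0,n]$. The set of all $g_n^{-1}g$, with $n\ge1$ and $g$ admissible over $(0,n]$, contains a rich set.

*Proof.* Put $g_0=1$ and $S_j=\{g_j^{-1}T[\theta_j,\sigma]g_{j-1}:\sigma\in\{0,1\}^W\}$. The set in the statement contains all the sets $\Sigma_m$ of Lemma 3.

By (4), the elements of $S_j$ are products of transvections along the vectors $g_j^{-1}e_i$. Moreover $S_j$ contains a nontrivial transvection along each of these vectors.

For large $m$, put $\mathcal E=\{g_j^{-1}e_i:j>m,\ i\le W\}$, and let $Y$ be the associated group. Then $\Sigma_m\subset Y$. The Zariski closure of $\Sigma_m$ is a group. For each $e\in\mathcal E$ it therefore contains $\tau_e(t)$ for infinitely many $t$, and hence for all $t$. So it contains $Y$.

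Finally, $g_jg_{j+1}^{-1}$ maps $\mathbb C^W\oplus0$ onto $0\oplus\mathbb C^W$. Thus the vectors of $\mathcal E$ coming from two consecutive indices span $\mathbb C^{2W}$. ∎

**Lemma 6.** For each $\varepsilon\in(0,1)$ there are $\ell$ and $\kappa>0$ such that every sequence in $\Theta^\ell$ admits an $(\varepsilon,\kappa)$-spreading list of admissible products over $(0,\ell]$.

*Proof.* Fix a point of $\Theta^{\mathbb N}$ and any reference configurations. Lemmas 5 and 4(b) give a spreading list of elements $g_n^{-1}g$. Extending by the reference configurations, we may use one $n$ for the whole list. Multiplication by $g_n$ gives a spreading list of admissible products over $(0,n]$.

The same configurations work, with half the constant, on a neighbourhood in $\Theta^{\mathbb N}$. Cover this compact space by finitely many such neighbourhoods. Extend the lists to a common length using fixed configurations. The added factors and their inverses are uniformly bounded. ∎

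**Lemma 7.** For each $\eta>0$ there is $\ell'$ such that every sequence in $\Theta^{\ell'}$ admits an admissible product $c$, over a nonempty subinterval, with $\operatorname{sv}_2(\hat c)<\eta$.

*Proof.* The conclusion is an open condition on finitely many coordinates. By compactness, it suffices to find such a product for each fixed $(\theta_j)\in\Theta^{\mathbb N}$.

Let $\mathcal K$ be the set of limits of sequences $\hat c_i$, where $c_i$ is admissible over a nonempty interval $(m_i,n_i]$ and $m_i\to\infty$. This set is nonempty and compact. Let $r$ be the minimal rank of its elements. It suffices to prove $r=1$.

Let $\ell_0,\kappa_0$ be given by Lemma 6 for $\varepsilon=1/2$. Choose $c_i$ as above, with $\hat c_i$ tending to an operator of rank $r$ and with $m_{i+1}>n_i+\ell_0+i$.

For $i<j$, take any admissible product $h$ over $(n_i+\ell_0,m_j]$. By Lemma 6 and (F2), some admissible product $a$ over $(n_i,n_i+\ell_0]$ satisfies
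$$\|hac_i\|\ge\kappa_0\|h\|\|a\|\|c_i\|.$$
The product $g_{ij}=hac_i$ is admissible over $(m_i,m_j]$. Setting $\operatorname{sv}_{r+1}=0$ if $r=\dim\mathbb V$, we get
$$\operatorname{sv}_{r+1}(\hat g_{ij})\le\kappa_0^{-1}\operatorname{sv}_{r+1}(\hat c_i)\longrightarrow0\qquad(i\to\infty).\tag{12}$$

Attach to the pair $i<j$ three objects: the operator $\hat g_{ij}$, the sequence $(\theta_{m_i+n})_{n\ge1}$, and the sequence of configurations of $g_{ij}$, continued by zeros. This triple lies in a compact metric space. Apply the infinite Ramsey theorem to successively finer finite partitions of that space, and take a diagonal sequence. We obtain $i_1<i_2<\cdots$ such that the triples attached to $(i_k,i_{k+1})$ converge. Call the limit $(\pi,\theta^\infty,\sigma^\infty)$.

Put $h_k=g_{i_ki_{k+1}}$. These are products over *adjacent* intervals whose lengths tend to infinity, and $\hat h_k\to\pi$. So $\pi\in\mathcal K$, and $\pi$ has rank $r$ by (12).

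Let $\Sigma$ be the rich set that Lemma 5 gives for $(\theta^\infty,\sigma^\infty)$. An element $s\in\Sigma$ corresponds to changing finitely many configurations of $\sigma^\infty$. For large $k$, make the same changes at the start of the interval of $h_k$. This replaces $h_k$ by an admissible product $h_ks^{(k)}$, where $s^{(k)}\to s$.

Consequently, for $s_1,\dots,s_q\in\Sigma$, the product
$$\big(h_{k+q}s_q^{(k+q)}\big)\cdots\big(h_{k+1}s_1^{(k+1)}\big)h_k$$
is admissible. After division by $\|h_{k+q}\|\cdots\|h_k\|$, it converges to $\pi s_q\pi\cdots\pi s_1\pi$. If this limit is nonzero, it is a positive multiple of an element of $\mathcal K$. Lemma 4(c) gives $r=1$. ∎

### 6.2. Construction of links

We use a simple Bernoulli decomposition, in the spirit of [AGKW]. At each site, draw two independent copies $V',V''$ and select one by a fair coin. This reproduces the law of the potential. Call a slice *active* if the event in (2) occurs at each of its sites.

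Condition on all the copies. On an active slice, $T_n$ has the form $T(L,M+\operatorname{diag}(\sigma_id_i))$, where $\sigma$ is uniform, $\delta\le|d_i|\le2R$ and $\|M-E\|\le2R$.

**Lemma 8.** There are $N$ and $\kappa_*>0$, depending only on $W,R,\delta$, with the following property. For each real $E$ there is $\kappa\in[\kappa_*,1]$ such that every block of $N$ active slices is $(\kappa,2^{-NW})$-good at $E$.

*Proof.* The uniform law on the configurations of the block dominates $2^{-NW}$ times any probability law on them. So we may choose the law $\nu$ freely.

*Large energies.* We first show that there is $\kappa\in(0,1/2]$, independent of $E$, with the following property. For each active slice and each $\xi\in\mathcal L$, some configuration puts $T_n\xi$ in the cone
$$\mathcal C=\{\xi'\in\mathbb V:|\langle\xi_0,\xi'\rangle|\ge\kappa|\xi'|\},$$
and some configuration puts $T_n^*\xi$ in $\mathcal C$.

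By (4), either vector is a multiple of $U(Z^*DZ)\xi'$. Here $\xi'\in\mathcal L$ does not depend on $\sigma$, the matrix $Z$ is $1$ or $L^{-1}$, and $D=\pm\operatorname{diag}(\sigma_id_i)$. Write $\xi'$ as the wedge of the columns of $\binom{P}{P'}$. Then
$$\langle\xi_0,U(Z^*DZ)\xi'\rangle=\det(P+Z^*DZP').$$
This is affine in each diagonal entry of $D$.

It is nonzero at $D=i1$. Indeed, if $(P+iZ^*ZP')w=0$, then $\langle P'w,Pw\rangle=-i|ZP'w|^2$. The left side is real by isotropy, so $P'w=Pw=0$ and $w=0$.

A nonzero multi-affine function cannot vanish at all vertices of a nondegenerate box. So the determinant is nonzero for some $\sigma$. Compactness in $(Z,d,\xi')$ gives a uniform $\kappa$.

As $|E|\to\infty$, we have $T_n/E\to\operatorname{diag}(L^{-1},0)$, uniformly over active slices. Choose $E_0$ so that, for $|E|\ge E_0$, each $\hat T_n$ is within $\kappa^4/32$ of a unimodular multiple of $\xi_0\xi_0^*$. Then $T_n$ and $T_n^*$ map each vector of $\mathcal C$ to a multiple of $\xi_0+e$ with $|e|\le1/32$. So they preserve $\mathcal C$.

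With fair coins, each slice thus gives a chance at least $2^{-W}$ of entering $\mathcal C$, and no later slice can leave it. Choose $\ell$ with $(1-2^{-W})^\ell\le\varepsilon_0$. Let $c$ be one slice with a fixed configuration. Let $a$ and $b$ each consist of at least $\ell$ slices with fair coins. This is a $\kappa$-link, with $f=\xi_0$ and $v$ a unimodular multiple of $\xi_0$.

*Bounded energies.* For $|E|\le E_0$, use Section 6.1 with $R'=E_0+2R$. Take new constants $\ell,\kappa$ from Lemma 6 with $\varepsilon=\varepsilon_0$. Then take $\ell'$ from Lemma 7 with $\eta=\kappa^4/32$.

In any active block of length at least $\ell'+2\ell$, choose $c$ as in Lemma 7, with at least $\ell$ slices on each side. By (F2), it satisfies (L1). On the $\ell$ slices immediately before $c$, and on the $\ell$ slices immediately after it, choose uniformly from a spreading list. Fix all other configurations. The spreading property gives (L2), because the fixed factors map Lagrangians to Lagrangians.

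Take $N$ large enough for both cases, and let $\kappa_*$ be the smaller of the two constants. ∎

A window $J$ contains $\lfloor|J|/N\rfloor$ disjoint blocks of length $N$. They are fully active independently, each with probability at least $p^{NW}$. Apply Proposition 2 conditionally on the copies, and then average. For all real $E$ and all data outside $J$,
$$\mathbb P\big(|G_n(E)|>2W(1+8/\kappa_*^2)\text{ at every cut of }J\big)\le\Big(1-\tfrac12(p/2)^{NW}\Big)^{\lfloor|J|/N\rfloor}.$$
Thus (W) holds at all energies with the same constants. The constants in Theorem 1 do not depend on $E_1$, so letting $E_1\to\infty$ proves Theorem A. ∎

## 7. Proof of Theorem B

Fix $E$, and let $S$ be the set of matrices $T(L,E-B)$ with $(L,B)$ in the support. The group $\mathrm{Sp}(2W,\mathbb R)$ is generated by real transvections, so each of its Zariski dense subsets is rich.

*Spreading words of equal length.* Fix $g\in S$, and apply Lemma 3 to $S_j=g^{-j}Sg^{j-1}$. Since $\Sigma_{m+1}=g^{-1}\Sigma_mg$, the resulting group $X$ is normalized by $g$. It contains $S_j$ for large $j$, and hence contains $S_1=g^{-1}S$.

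Thus $S$ normalizes $X$. By Zariski density, $X$ is normal in $\mathrm{Sp}(2W,\mathbb R)$. It is not central, since otherwise $S$ would generate an abelian group. Therefore $X=\mathrm{Sp}(2W,\mathbb R)$.

It follows that the increasing union $\bigcup_ng^{-n}S^n$ is rich. By Lemma 4(b), some $S^\ell$ contains an $(\varepsilon_0,2\kappa)$-spreading list with $\kappa>0$.

*A contracting word.* The Zariski closure of the semigroup $\Sigma$ generated by $S$ is a group, by the chain argument in Lemma 3. So $\Sigma$ is rich. Lemma 4(c) applies to the closure $\mathcal K$ of $\{\hat s:s\in\Sigma\}$. It gives $c\in\Sigma$ with $\operatorname{sv}_2(\hat c)<\kappa^4/64$.

*The link.* Choose $a$ and $b$ uniformly from the spreading list, and spell out $a,c,b$ as words in points of the support. Replace each letter by an independent sample of the slice data, conditioned to lie in a small neighbourhood of that letter. Call the resulting law $\nu$.

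If the neighbourhoods are small enough, $\nu$ gives a $\kappa$-link at every energy in a neighbourhood of $E$. Moreover $\nu$ is a finite mixture of conditionings of the product law on events of positive probability. So the product law dominates $\rho\nu$ for some $\rho>0$.

By stationarity and Proposition 2, (W) holds uniformly near $E$. By compactness, it holds uniformly on each bounded interval. Theorem 1, applied with $E_1=1,2,\dots$, proves Theorem B. ∎

## References

[AGKW] M. Aizenman, F. Germinet, A. Klein, S. Warzel, *On Bernoulli decompositions for random variables, concentration bounds, and spectral localization*, Probab. Theory Related Fields 143 (2009).

[CKM] R. Carmona, A. Klein, F. Martinelli, *Anderson localization for Bernoulli and other singular potentials*, Comm. Math. Phys. 108 (1987).

[GK] A. Gorodetski, V. Kleptsyn, *Non-stationary Anderson localization*, arXiv:2403.15970.

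[GM] I. Goldsheid, G. Margulis, *Lyapunov indices of a product of random matrices*, Russian Math. Surveys 44 (1989).

[Go] I. Goldsheid, *Zariski closure of subgroups of the symplectic group and Lyapunov exponents of the Schrödinger operator on the strip*, Comm. Math. Phys. 174 (1995).

[Gou] S. Gouëzel, *Exponential bounds for random walks on hyperbolic spaces without moment conditions*, Tunisian J. Math. 4 (2022).

[GR] Y. Guivarc'h, A. Raugi, *Frontière de Furstenberg, propriétés de contraction et théorèmes de convergence*, Z. Wahrsch. Verw. Gebiete 69 (1985).

[GS] K. Gelfert, G. Salcedo, *Synchronization rates and limit laws for random dynamical systems*, arXiv:2311.11338.

[GZ] L. Ge, X. Zhao, *Exponential dynamical localization in expectation for the one dimensional Anderson model*, J. Spectr. Theory 10 (2020).

[H] O. Hurtado, *Localization for heavy-tailed Anderson models*, J. Spectr. Theory 16 (2026), 645–661.

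[JZ] S. Jitomirskaya, X. Zhu, *Large deviations of the Lyapunov exponent and localization for the 1D Anderson model*, Comm. Math. Phys. 370 (2019).

[KLS] A. Klein, J. Lacroix, A. Speis, *Localization for the Anderson model on a strip with singular potentials*, J. Funct. Anal. 94 (1990).

[MS] D. Macera, S. Sodin, *Anderson localisation for quasi-one-dimensional random operators*, Ann. Henri Poincaré 23 (2022); arXiv:2110.00097.

[P] A. Péneau, *Limit theorems for a strongly irreducible product of independent random matrices under optimal moment assumptions*, preprint (2024).
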